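\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{An asymptotic form of Hal\'asz's theorem and its consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the mean value of an arbitrary divisor-bounded multiplicative function, with no hypothesis on its distribution at the primes. The formula has boundedly many main terms, each built from $x^{it}$, a short Euler product and a solution of Wirsing's integral equation. The error is $O((\log x)^{-1+\delta})$, and the exponent $-1$ cannot be improved.

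We then show that the only obstruction to going further comes from integers with few large prime factors. If those with at most two prime factors above $x^{\e}$ are set aside, the error is at most $\e$ times the quantity in Hal\'asz's bound, for every function. On a set of density $1-o(1)$ that does not depend on the function, we obtain an expansion with error $O((\log x)^{-A})$ for any $A$.

As applications, we evaluate the logarithmic means of complex-valued multiplicative functions, and we prove a unique continuation principle for partial sums.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Fix $\kappa\ge1$, and let $\mc F_\kappa$ be the class of multiplicative $f:\mb N\to\mb C$ with $|f(n)|\le d_\kappa(n)$ for all $n$. Thus $\mc F_1$ consists of all $1$-bounded multiplicative functions. Write
$$
\tilde M_f(x):=\frac1x\sum_{n\le x}f(n),\qquad L_f(x):=\sum_{n\le x}\frac{f(n)}n,
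$$
and
$$
S(t;y,w):=\sum_{y<p\le w}\frac{f(p)}{p^{1+it}},\qquad H(x):=\max_{t\in\mb R}\frac{\exp(\re S(t;1,x))}{|1+it|}.
$$
One always has $1\ll H(x)\ll(\log x)^\kappa$. Up to powers of $\log\log x$, Hal\'asz's theorem bounds $\tilde M_f(x)$ by $H(x)/\log x$ (see \cite{Hal71,GSDecay,GHS}). This paper is concerned with replacing that inequality by an asymptotic formula.

The available formulae need information about $f$ at the primes. The Landau--Selberg--Delange method requires $f(p)$ to have an average \cite{Ten,GK,BT}. The theorems of Wirsing \cite{Wir} and Hal\'asz \cite{Hal68}, and their developments by Elliott \cite{Ell} and Tenenbaum \cite{TenMV}, give a main term when some twist $f(n)n^{-it}$ is close to a non-negative function. Granville and Soundararajan \cite{GSSpec,GSDecay} approximate a general mean value by an Euler product times a solution of an integral equation, but their error term can be much larger than Hal\'asz's bound.

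Two earlier statements come closest to ours. Soundararajan \cite[Thm.~2.1]{Sou} proved that mean values satisfy a linear recurrence of bounded order, up to $O((\log x)^{-1+\e})$. Granville, Harper and Soundararajan \cite[Sec.~1.1]{GHS} announced that, with the same error, Perron's integral may be restricted to boundedly many short intervals, and that these integrals can be evaluated under suitable assumptions. Klurman and Mangerel \cite{KM} report that this work has not appeared, and they pose the problem of a general asymptotic form of Hal\'asz's theorem. They treat its logarithmic analogue, comparing $L_f$ with $\tilde M_{1*f}$. For real $f\in\mc F_1$ their additive error is $O((\log x)^{2/\pi-1})$.

We shall evaluate the main terms with no assumption on $f\in\mc F_\kappa$. We shall also treat the range beyond $(\log x)^{-1+\e}$, both when $H(x)$ is small and when a larger saving is wanted.

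\subsection{Main results}
Let $X$ be large, and put $L:=\log X$ and $\ell:=\log\log X$. Given an integer $N\ge1$, fix a smooth, even, real function $k$ supported on $[-\frac12,\frac12]$ whose transform $\hat k(\xi):=\int k(v)e^{-i\xi v}dv$ satisfies
\begin{equation}\label{eq:k}
0\le\hat k(\xi)\le1,\qquad \hat k(\xi)=1+O(\xi^{2N}),\qquad \hat k(\xi)\ll e^{-\sqrt{|\xi|}}.
\end{equation}
Such a function is constructed in Section \ref{sec:aux}. Our formulae involve a parameter $y$. The primes up to $y$ enter through
$$
F_y(s):=\prod_{p\le y}\sum_{j\ge0}\frac{f(p^j)}{p^{js}},\qquad c_j(t):=\frac1{j!}\Big(\frac{F_y(s)}s\Big)^{(j)}\Big|_{s=1+it}.
$$
The remaining primes enter only through
$$
\chi_t(v):=v\theta_t(v),\qquad \theta_t(v):=\sum_{y<p\le X}\frac{f(p)}{p^{1+it}}\,k\Big(v-\frac{\log p}{\log y}\Big).
$$
The function $\chi_t$ is bounded, and $\chi_t(v)$ is a weighted average of $f(p)p^{-it}$ over $y^{v-1/2}<p<y^{v+1/2}$. Let $\omega_t:=\sum_{n\ge1}\theta_t^{*n}/n!$. This is the solution of Wirsing's equation
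$$
u\,\omega_t(u)=\chi_t(u)+\int_0^u\chi_t(v)\,\omega_t(u-v)\,dv,
$$
which for the kernel $1_{[1,\infty)}$ defines Buchstab's function. Throughout, $u:=\log x/\log y$.

\begin{thm}\label{thm:main}
There are $c,C>0$, depending only on $\kappa$, with the following property. Let $N\ge1$ be fixed, let $f\in\mc F_\kappa$, and let $\ell^{2/3}\log\ell\le V\le\ell$. Then there are a number $y$ with $e^{cV}\le\log y\le e^V$ and a set $\mc T\subset\mb R$ with $|\mc T|\le C(\ell/V)^2$ such that, for $\sqrt X\le x\le X$,
\begin{equation}\label{eq:main}
\tilde M_f(x)=\sum_{t\in\mc T}x^{it}\sum_{0\le j<N}\frac{c_j(t)\,\omega_t^{(j)}(u)}{(\log y)^{j+1}}+O_{\kappa,N}\Big(\frac{H(X)e^{-cNV^3/\ell^2}+e^V}{\log X}\Big).
\end{equation}
\end{thm}

Two choices of the parameters are worth stating separately.

\begin{cor}\label{cor:main}
Let $f\in\mc F_\kappa$.

(a) Given $\delta\in(0,1)$, formula \eqref{eq:main} holds with $|\mc T|\ll\delta^{-2}$, $N\ll\delta^{-3}$ and error term $O_{\kappa,\delta}((\log X)^{-1+\delta})$.

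(b) If $\log H(X)\ge2\kappa\,\ell^{2/3}\log\ell$, then there are $y$ and $\mc T$, with $|\mc T|\ll(\ell/\log H(X))^2$, such that for $\sqrt X\le x\le X$ and some $c'=c'(\kappa)>0$,
$$
\tilde M_f(x)=\sum_{t\in\mc T}\frac{x^{it}}{1+it}\,\frac{F_y(1+it)}{\log y}\,\omega_t(u)+O\Big(\frac{H(X)}{\log X}\exp\Big(-\frac{c'(\log H(X))^3}{\ell^2}\Big)\Big).
$$
\end{cor}

By (a), the mean value is asymptotic to the main term whenever it exceeds $(\log x)^{-1+2\delta}$ in modulus. In (b) the error is smaller than Hal\'asz's bound by any power of $\log\log X$. We do not claim a closed form for $\omega_t$, and the main terms may cancel at a given $x$.

\begin{rem}\label{rem:opt}
The exponent $-1$ is optimal. Following \cite{Sou}, take $f(p)=1$ for $X/2<p\le X$, and let $f$ vanish at all other prime powers. Then $H(X)\asymp1$ and $\tilde M_f(X)\sim1/(2\log X)$, while each summand in \eqref{eq:main} is $O(1/(\log y\log X))$.
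\end{rem}

\subsubsection{Beyond the barrier $1/\log x$}
The example in Remark \ref{rem:opt} is carried by the primes. Our next two theorems show that integers with few large prime factors are responsible for every such obstruction.

Let $\tilde M_f(x;z,m)$ be the contribution to $\tilde M_f(x)$ of the $n$ having at least $m$ prime factors greater than $z$, counted with multiplicity. For $y\le z$, write $\theta_t=\theta_{t,1}+\theta_{t,2}$ according as $p\le z$ or $p>z$. The corresponding part of $\omega_t$ is
$$
\omega_{t,m}:=\sum_{i\ge0}\sum_{n\ge m}\frac{\theta_{t,1}^{*i}*\theta_{t,2}^{*n}}{i!\,n!}.
$$

\begin{thm}\label{thm:all}
Let $0<\e<1/10$ and $N=1$. There is $C=C(\e,\kappa)$ such that the following holds for every $f\in\mc F_\kappa$ and $X\ge C$. Put $z=X^\e$. Then there are $y\in[X^{1/C},z]$ and $\mc T\subset\mb R$ with $|\mc T|\le C$ such that, for $\sqrt X\le x\le X$,
$$
\Big|\tilde M_f(x;z,3)-\sum_{t\in\mc T}\frac{x^{it}}{1+it}\,\frac{F_y(1+it)}{\log y}\,\omega_{t,3}(u)\Big|\le\e\,\frac{H(X)}{\log X}.
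$$
\end{thm}

There is no condition on $H(X)$ here, no secondary error term and no factor $\log\log X$. Moreover, $u$ is bounded.

\begin{thm}\label{thm:typical}
Let $A\ge2$, $z=\exp(\sqrt{\log X})$ and $m=\lceil\frac14\log\log X\rceil$. There is $N=N(A,\kappa)$ such that the following holds for every $f\in\mc F_\kappa$. There are $y$ with $L^{1/4}\le\log y\le L^{1/2}$ and $\mc T\subset\mb R$ with $|\mc T|\le N$ such that, for $\sqrt X\le x\le X$,
$$
\tilde M_f(x;z,m)=\sum_{t\in\mc T}x^{it}\sum_{0\le j<N}\frac{c_j(t)\,\omega_{t,m}^{(j)}(u)}{(\log y)^{j+1}}+O_{A,\kappa}\Big(\frac1{(\log X)^A}\Big).
$$
\end{thm}

The omitted integers do not depend on $f$. By the standard upper bound for non-negative multiplicative functions, they have density $O(\e\log^2(1/\e))$ in Theorem \ref{thm:all} and $O((\log X)^{-1/14})$ in Theorem \ref{thm:typical}.

\section{Applications}
\subsection{Logarithmic means of complex-valued functions}
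For complex $f\in\mc F_1$, Klurman and Mangerel \cite[Thm.~1.5]{KM} compare $L_f(x)$ with $\tilde M_g(w_0x)$, where $g=1*f$ and $w_0=e^{1-\gamma}$. They leave the analysis of $\tilde M_g$ open. Since $g\in\mc F_2$, Theorem \ref{thm:main} supplies it. The same data evaluate $L_f$ itself.

\begin{thm}\label{thm:log}
Let $f\in\mc F_\kappa$ and $g=1*f$. Let $y$, $\mc T$, $\omega_t$ and $H$ be those attached to $g\in\mc F_{\kappa+1}$ in Theorem \ref{thm:main}, and let $G_y$ be the Euler product of $g$ over $p\le y$. Then \eqref{eq:main} holds with $L_f(x)$ on the left and
$$
c_j(t)=\frac1{j!}\Big(\frac{G_y(s)}{(s-1)\zeta(s)}\Big)^{(j)}\Big|_{s=1+it}.
$$
In particular, $L_f(x)$ is a sum of $O_{\kappa,\delta}(1)$ such terms, up to an error $O_{\kappa,\delta}((\log x)^{-1+\delta})$.
\end{thm}

The constant $w_0$ is visible in the expansion
$$
\frac1{(s-1)\zeta(s)}=\frac{w_0^{s-1}}s+O(|s-1|^2).
$$
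This approximation is useful only near $t=0$. The other frequencies, which lie in the error term of \cite{KM}, are evaluated in Theorem \ref{thm:log}.

\subsection{Unique continuation for partial sums}
A mean value that is small on a set of positive measure must be small nearby.

\begin{cor}\label{cor:remez}
Let $\delta\in(0,1)$. There is $C=C(\delta,\kappa)$ such that for every $f\in\mc F_\kappa$, every $X\ge C$, every interval $I\subseteq[L/2,L]$ with $|I|\le L^{1/C}$, and every $E\subseteq I$ of positive measure,
$$
\sup_{v\in I}|\tilde M_f(e^v)|\le\Big(\frac{C|I|}{|E|}\Big)^C\Big(\sup_{v\in E}|\tilde M_f(e^v)|+\frac1{(\log X)^{1-\delta}}\Big).
$$
The same holds for $L_f$. It also holds for the sums in Theorem \ref{thm:typical}, with $1-\delta$ replaced by any $A$ and with $C=C(A,\kappa)$.
\end{cor}

For example, suppose that $|\tilde M_f(x)|\ge(\log X)^{-1+3\delta}$ at a single point of $[X/2,X]$. Then $|\tilde M_f(x)|\ge(\log X)^{-1+2\delta}$ for all but a proportion $o(1)$ of that interval. Corollary \ref{cor:main}(a) is then a true asymptotic formula for almost all $x$ in it.

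\section{Proof ideas}
In the variable $v=\log x$, the mean value is essentially a convolution $a*e^\nu$. Here $a$ comes from the $y$-smooth numbers and $\nu=\sum_{p>y}f(p)p^{-1}\delta_{\log p}$. The main term at $t$ arises on replacing $\hat a$ by its Taylor polynomial at $t$, and $\hat\nu(\tau)$ by $\hat k((\tau-t)\log y)\hat\nu(\tau)$.

As in \cite{BGS,Sou}, Bessel's inequality shows that $\hat\nu$ is large near only a few frequencies. The replacements above are accurate for those much closer to $t$ than $1/\log y$, and they suppress those much farther away. We choose $y$ by the pigeonhole principle so that no intermediate distance occurs.

Each resulting error has the form $b*e^\mu$, where $b$ is concentrated on a short interval. Proposition \ref{prop:hal} is a version of Hal\'asz's inequality for such expressions. Its proof isolates the two largest prime factors, in the spirit of \cite{GHS,GHS2}.

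Requiring $m$ large prime factors replaces $\exp(P)$ by $\sum_{n\ge m}P^n/n!$, where $P$ is the sum over the large primes. Plancherel's theorem uses up two factors of $P$, and each further factor gives a saving where $P$ is small. One such factor proves Theorem \ref{thm:all}, and $\asymp\log\log X$ of them prove Theorem \ref{thm:typical}. Restricting to typical factorisations is a familiar device from \cite{MR}.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:log}}
\subsection{Auxiliary bounds}\label{sec:aux}
We take $A=2$ except in Theorem \ref{thm:typical}, and put
$$
T:=L^{A+\kappa+1},\qquad\eta:=T^{-3},\qquad\varrho:=\eta^{-1}1_{[0,\eta]},\qquad W:=\log y.
$$
We shall always have $W\ge\ell^3$ and $\mc T\subset[-T,T]$. Implied constants may depend on $\kappa$, $A$ and $N$. A quantity is \emph{negligible} if it is $O(L^{-A-1})$.

For a complex measure $\mu$ on $\mb R$, let $\|\mu\|$ be its total variation, $\hat\mu(\tau):=\int e^{-i\tau v}d\mu(v)$, and $e^\mu:=\sum_{n\ge0}\mu^{*n}/n!$. Integrable functions are regarded as measures.

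Compactly supported functions of Gevrey class $3/2$ have Fourier transforms that are $O(\exp(-c|\xi|^{2/3}))$ for some $c>0$. Let $k_0$ be an even probability density of this class on $[-\frac1{4N},\frac1{4N}]$. Then $\hat k:=1-(1-\hat k_0^2)^N$ defines a function as in \eqref{eq:k}. We also fix $\Phi$ in this class with $1_{[-1,1]}\le\Phi\le1_{[-2,2]}$. Its inverse transform, and each derivative of it, is $O(e^{-2\sqrt{|v|}})$.

To treat both theorems together, let
$$
\mc M(v):=\sum_n\frac{f(n)}nK(v-\log n),
$$
where $K$ is one of
$$
K_0(v):=e^{-v}1_{v\ge0},\qquad K_1(v):=\sum_{d\le e^v}\frac{\mu(d)}d
$$
(in $K_1$, $\mu$ is the M\"obius function). For $K_0$ we have $\mc M(v)=\tilde M_f(e^v)$. For $K_1$, with $g$ and $\kappa+1$ in place of $f$ and $\kappa$, we obtain $L_f(e^v)$. With $s=1+i\tau$, the transforms are $1/s$ and $1/((s-1)\zeta(s))$. The classical zero-free region gives, in both cases,
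\begin{equation}\label{eq:K}
K(v)\ll e^{-c\sqrt{|v|}},\qquad\hat K^{(j)}(\tau)\ll_j\frac{(\log(2+|\tau|))^{j+1}}{1+|\tau|}.
\end{equation}
Let $P^+(n)$ denote the largest prime factor of $n$, and define
$$
a(v):=\sum_{P^+(n)\le y}\frac{f(n)}nK(v-\log n),\qquad\nu:=\sum_{y<p\le X}\frac{f(p)}p\delta_{\log p}.
$$
Then $\hat a(\tau)=F_y(1+i\tau)\hat K(\tau)$ and $\hat\nu(\tau)=S(\tau;y,X)$. Put $E_t:=\exp(\re S(t;1,y))/|1+it|$. By Mertens' theorem, for $2\le w\le w'$,
\begin{equation}\label{eq:triv}
E_t\ll\frac{W^\kappa}{1+|t|},\qquad|S(\tau;w,w')|\le\kappa\log\frac{\log w'}{\log w}+O(1).
\end{equation}
Since $\eta^{-2}\le y$, the Brun--Titchmarsh inequality gives
\begin{equation}\label{eq:BT}
(|\nu|*\varrho)(v)\ll1/v\qquad(v>0).
\end{equation}

\begin{lem}\label{lem:basic}
(a) For $2\le w\le X$ we have $1\ll H(w)\ll H(X)$.

(b) If $|t|\le T$ and $|\tau-t|\le1/(2W)$, then $\hat a^{(j)}(\tau)\ll_j\ell E_tW^j$. For $K=K_0$ the factor $\ell$ may be omitted.

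(c) For all real $t,\tau$ and $y\le w\le X$,
$$
E_t\exp(\re S(\tau;y,w))\ll H(w)(1+W|\tau-t|)^{2\kappa+1}.
$$
\end{lem}
\begin{proof}
(a) The function $s^{-1}\exp(\sum_{p\le X}f(p)p^{-s})$ is holomorphic in $\re s\ge1$ and tends to $0$ at infinity. Its modulus there is therefore at most $H(X)$. At $s=1+1/\log w+it$ that modulus is $\asymp\exp(\re S(t;1,w))/|1+it|$. Hence $H(w)\ll H(X)$, and likewise $1\ll H(2)\ll H(w)$.

(b) Let $|s-1-it|\le1/W$. The Euler factor at $p$ has modulus at most $\exp(\re f(p)p^{-s}+O(p^{-3/2}))$, and $\sum_{p\le y}|p^{-s}-p^{-1-it}|\ll1$. Thus $F_y(s)\ll\exp(\re S(t;1,y))$. Now apply Cauchy's estimate, Leibniz's rule and \eqref{eq:K}. For $K_0$, \eqref{eq:K} holds without logarithms.

(c) We have
\begin{align*}
|S(t;1,y)-S(\tau;1,y)|&\le\kappa\sum_{p\le y}\frac{\min(2,|\tau-t|\log p)}p\\
&\le2\kappa\log(1+W|\tau-t|)+O(1).
\end{align*}
Hence $E_t\ll E_\tau(1+W|\tau-t|)^{2\kappa+1}$. Finally, $E_\tau\exp(\re S(\tau;y,w))\le H(w)$.
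\end{proof}

\begin{lem}\label{lem:reduce}
For $L/2\le v\le L$, the difference $\mc M(v)-(\varrho*\varrho*a*e^\nu)(v)$ is negligible.
\end{lem}
\begin{proof}
We have $e^\nu=\sum\tilde f(n)n^{-1}\delta_{\log n}$, summed over the $n$ composed of primes in $(y,X]$, where $\tilde f$ is multiplicative with $\tilde f(p^j)=f(p)^j/j!$. Here $|\tilde f|\le d_\kappa$, and $\tilde f=f$ on squarefree numbers. So $\sum|f(n)-\tilde f(n)|/n\ll(L/W)^\kappa/y$ over these $n$. As $|a|\ll W^\kappa$, we get $\mc M=a*e^\nu+O(L^\kappa/y)$ on $(-\infty,L]$.

By Shiu's theorem \cite{Shiu}, the sum of $d_\kappa(n)$ over $xe^{-2\eta}<n\le x$ is $O(\eta xL^\kappa)$ for $\sqrt X\le x\le X$. Thus $\mc M$ varies by $O(\eta L^\kappa)$ on $[v-2\eta,v]$.
\end{proof}

We next describe the main terms in the same language. Put
$$
k_t(v):=e^{itv}W^{-1}k(v/W),\qquad\lambda_t(\tau):=\hat k_t(\tau)=\hat k(W(\tau-t)),\qquad\nu_t:=\nu*k_t.
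$$
The measure $\nu_t$ has density $e^{itv}W^{-1}\theta_t(v/W)$, so $e^{\nu_t}-\delta_0$ has density $e^{itv}W^{-1}\omega_t(v/W)$. Let $\mc M_t(v)$ be the term indexed by $t$ in \eqref{eq:main} at $x=e^v$, with the $c_j(t)$ belonging to $K$. Let $Q_t$ be the Taylor polynomial of $\hat a$ at $t$ of degree $N-1$. Then
$$
\widehat{\mc M}_t=Q_t\cdot(\exp(\lambda_t\hat\nu)-1),\qquad Q_t(\tau)\ll\ell E_t(1+W|\tau-t|)^{N-1}.
$$
By \eqref{eq:k} and \eqref{eq:triv},
\begin{equation}\label{eq:decay}
\widehat{\mc M}_t(\tau)\ll L^{\kappa+1}\exp\big(-\tfrac12\sqrt{W|\tau-t|}\big).
\end{equation}
Fourier inversion now gives, for each $n\ge0$,
\begin{equation}\label{eq:deriv}
\frac{d^n}{dv^n}\big(e^{-itv}\mc M_t(v)\big)\ll_nL^{\kappa+1}W^{-n}.
\end{equation}
In particular $\mc M_t'\ll TL^{\kappa+1}$, so $\mc M_t-\varrho*\varrho*\mc M_t$ is negligible.

\subsection{A Hal\'asz inequality for measures}
For $Y\ge1$ let $w_Y(v):=\exp(\sqrt{|v|/Y})$ and $\|\mu\|_Y:=\int w_Y\,d|\mu|$. Since $w_Y(v+v')\le w_Y(v)w_Y(v')$, this norm is submultiplicative under convolution. Put $V_j:=2^jW$.

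\begin{prop}\label{prop:hal}
Let $B\ge1$ be fixed and $W\le Z\le\sqrt L$. Let $\mu=\mu_0+\dots+\mu_n$ with $n\le2\ell$, where $\mu_j$ is supported on $[0,3V_j]$ and $|\mu_j|*\varrho\le B/V_j$. Let $b$ be a measure with $\|b\|_Z\le L^B$, and set
$$
\Lambda:=\max_{0\le j\le n}\Big(1+\frac Z{V_j}\Big)^{1/2}\sup_{\tau\in\mb R}|\hat b(\tau)|\exp\Big(\re\sum_{i<j}\hat\mu_i(\tau)\Big).
$$
Then for $v\ge L/2$,
$$
(\varrho*\varrho*b*e^\mu)(v)\ll_B\frac{\ell^6}L\,(1+\|b\|+\Lambda).
$$
\end{prop}
\begin{proof}
Let $h_{-1}:=\varrho*b$, and for $j\ge0$ let
$$
h_j:=\varrho*b*e^{\mu_0+\dots+\mu_j},\qquad D_j:=\varrho*(e^{\mu_j}-\delta_0).
$$
Suppose that $Y\ge\max(Z,V_j)$. Then $\|\mu_i\|_Y\ll1$ for $i\le j$. Also $|D_j|\le(|\mu_j|*\varrho)*e^{|\mu_j|}$. Therefore
\begin{equation}\label{eq:weights}
\|h_{j-1}\|_Y+\|h_j\|_Y\le L^{O(1)},\qquad\sup_vw_Y(v)|D_j(v)|\ll\frac1{V_j},\qquad\|D_j\|\ll1.
\end{equation}
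In particular $\|D_j\|_{L^2}\ll V_j^{-1/2}$.

Take $Y=Z+V_j$. Since $h_j-h_{j-1}=b*e^{\mu_0+\dots+\mu_{j-1}}*D_j$, Plancherel's theorem gives $\|h_j-h_{j-1}\|_{L^2}\ll\Lambda Y^{-1/2}$. We use the Cauchy--Schwarz inequality on $|v|\le Y\ell^3$, and \eqref{eq:weights} elsewhere, to get
$$
\|h_j-h_{j-1}\|\ll\ell^{3/2}\Lambda+L^{O(1)}e^{-\ell^{3/2}}.
$$
Summing, we find that $\|h_j\|\ll1+\|b\|+\ell^{5/2}\Lambda$ for every $j$.

Now write
$$
\varrho*h_n=\varrho*h_{-1}+\sum_{0\le j\le n}h_{j-1}*D_j.
$$
The terms with $V_j>L/\ell^3$ contribute $O(\ell^3L^{-1}\max_j\|h_j\|)$ in total. For the other terms, and for $\varrho*h_{-1}$, use \eqref{eq:weights} with $Y=L/\ell^3$. Each is at most $L^{O(1)}/w_Y(v)$, which is negligible for $v\ge L/2$.
\end{proof}

We split $\nu$ into its restrictions to the intervals $(V_j,2V_j]$, and we split $\nu_t$ by convolving these pieces with $k_t$. By \eqref{eq:BT}, the proposition applies to $\mu=\alpha\nu+\beta\nu_t$ for bounded complex $\alpha,\beta$. In that case
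\begin{equation}\label{eq:partial}
\sum_{i<j}\hat\mu_i(\tau)=(\alpha+\beta\lambda_t(\tau))\,S(\tau;y,w),\qquad w=\min(e^{V_j},X).
\end{equation}

\subsection{Choosing the frequencies}
\begin{lem}\label{lem:few}
Let $\ell^3\le Z\le L$, $z=e^Z$ and $\ell^{2/3}\le U\le\ell$. The set
$$
\mc S:=\Big\{\tau\in[-T,T]:\ \max_{z\le w\le X}|S(\tau;z,w)|\ge U\Big\}
$$
is covered by at most $C_0(\ell/U)^2$ intervals of radius $1/Z$ centred in $\mc S$, where $C_0=C_0(\kappa)\ge1$.
\end{lem}
\begin{proof}
Let $\tau_1,\dots,\tau_J$ be a maximal $1/Z$-separated subset of $\mc S$, with maxima attained at $w_1,\dots,w_J$. For suitable unimodular $\xi_j$,
$$
JU\le\kappa\sum_{z<p\le X}\frac1p\Big|\sum_{j\le J}\xi_jp^{-i\tau_j}1_{p\le w_j}\Big|.
$$
For $1/Z\le|\beta|\le2T$, the prime number theorem gives
$$
\sum_{z<p\le w}p^{-1-i\beta}=\int_Z^{\log w}e^{-i\beta v}\frac{dv}v+O\big(Te^{-c\sqrt Z}\big)\ll1.
$$
The Cauchy--Schwarz inequality now yields $J^2U^2\ll_\kappa\ell(J\ell+J^2)$. Since $U^2/\ell\to\infty$, the claim follows.
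\end{proof}

\begin{lem}\label{lem:cluster}
Let $R\ge2$, and suppose that $\mc S\subset\mb R$ is covered by at most $J$ intervals of radius $r_0$. Then there are $r\in[r_0,R^{3J}r_0]$ and an $R^2r$-separated set $\mc T$ of their centres such that every point of $\mc S$ lies within $r$ of $\mc T$.
\end{lem}
\begin{proof}
Begin with all the centres and $r=r_0$. While two centres are closer than $R^2r$, delete one of them and replace $r$ by $R^3r$. The covering property is preserved, and there are fewer than $J$ steps.
\end{proof}

Whenever Lemma \ref{lem:cluster} is applied, we define $y$ by $W=1/(Rr)$. Thus
\begin{equation}\label{eq:sep}
r=\frac1{RW},\qquad|t-t'|\ge\frac RW\quad\text{for distinct }t,t'\in\mc T.
\end{equation}
When it is applied to the set in Lemma \ref{lem:few}, we take
\begin{equation}\label{eq:JR}
J:=\lceil C_0(\ell/U)^2\rceil,\qquad R:=Z^{1/(6J+2)},\qquad\text{so that}\quad\sqrt Z\le W\le Z.
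\end{equation}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:log}]
Put $U:=V/(\kappa+3)$ and $Z:=e^U$. Choose $y$ and $\mc T$ by Lemmas \ref{lem:few} and \ref{lem:cluster}, with the parameters \eqref{eq:JR}. They have the asserted sizes and do not depend on $K$. We have $\log R\asymp_\kappa V^3/\ell^2\ge(\log\ell)^3$, so $R$ and $Z$ exceed any fixed power of $\ell$. By \eqref{eq:triv} and the definition of $\mc S$,
\begin{equation}\label{eq:minor}
W^\kappa\exp|S(\tau;y,w)|\ll Z^{\kappa+1}\qquad(\tau\in[-T,T]\setminus\mc S,\ y\le w\le X).
\end{equation}

For $t\in\mc T$ define functions $\phi_t$ and $q_t$ by
$$
\hat\phi_t(\tau)=\Phi\Big(\frac{\tau-t}r\Big),\qquad\hat q_t(\tau)=Q_t(\tau)\,\Phi\Big(\frac{W(\tau-t)}{\ell^3}\Big).
$$
Since $r\ge1/Z$, we have $\|\phi_t\|_Z\ll1$. Lemma \ref{lem:basic}(b) gives $\|q_t\|_Z\ll\ell^{3N}E_t$. From \eqref{eq:K} and $w_Z(\log n)\le e\,n^{1/W}$ we get $\|a\|_Z\ll W^\kappa$.

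By \eqref{eq:decay}, $\mc M_t-q_t*(e^{\nu_t}-\delta_0)$ is negligible everywhere. Also $q_t(v)$ is negligible for $v\ge L/3$. In view of Lemma \ref{lem:reduce} and \eqref{eq:deriv}, it remains to bound $\varrho*\varrho*\Delta$ on $[L/2,L]$, where
$$
\Delta:=a*e^\nu-\sum_{t\in\mc T}q_t*e^{\nu_t}=\Delta_0+\sum_{t\in\mc T}(\Delta_{1,t}+\Delta_{2,t}-\Delta_{3,t})
$$
and
\begin{align*}
\Delta_0&:=\Big(a-\sum_ta*\phi_t\Big)*e^\nu,&\Delta_{1,t}&:=(a-q_t)*\phi_t*e^\nu,\\
\Delta_{2,t}&:=q_t*\phi_t*(e^\nu-e^{\nu_t}),&\Delta_{3,t}&:=(q_t-q_t*\phi_t)*e^{\nu_t}.
\end{align*}
We apply Proposition \ref{prop:hal} to each piece. Every $b$ below satisfies $\|b\|_Z\ll Z^{\kappa+2}$, so only $\Lambda$ has to be estimated. Note that $(1+Z/V_j)^{1/2}\ll Z^{1/4}$.

\emph{The term $\Delta_0$.} Take $b=a-\sum_ta*\phi_t$. The $\hat\phi_t$ have disjoint supports, so $|\hat b|\le|\hat a|\ll W^\kappa$, and $\hat b$ vanishes on $\mc S$. For $|\tau|\le T$ we use \eqref{eq:minor}. For $|\tau|>T$ we have $|\hat a(\tau)|\exp|S(\tau;y,w)|\ll L^\kappa(\log T)/T\ll1$. Hence $\Lambda\ll Z^{\kappa+2}$.

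\emph{The term $\Delta_{1,t}$.} Take $b=(a-q_t)*\phi_t$. Then $\hat b$ is supported on $|\tau-t|\le2r$, where Taylor's theorem and Lemma \ref{lem:basic}(b) give $\hat b\ll\ell E_tR^{-N}$. By Lemma \ref{lem:basic}(c),
$$
|\hat b(\tau)|\exp(\re S(\tau;y,w))\ll\ell R^{-N}H(w).
$$
We use $H(w)\ll Z^\kappa$ when $V_j\le Z$, and $H(w)\ll H(X)$ otherwise. This gives
\begin{equation}\label{eq:major}
\Lambda\ll\ell R^{-N}H(X)+Z^{\kappa+2}.
\end{equation}

\emph{The term $\Delta_{2,t}$.} Since $\nu-\nu_t=(\delta_0-k_t)*\nu$, Cauchy's formula gives
\begin{align*}
e^\nu-e^{\nu_t}&=(\delta_0-k_t)*\int_0^1\nu*e^{\alpha\nu+(1-\alpha)\nu_t}\,d\alpha\\
&=(\delta_0-k_t)*\int_0^1\frac1{2\pi i}\oint_{|\xi|=1/\ell}e^{(\alpha+\xi)\nu+(1-\alpha)\nu_t}\,\frac{d\xi}{\xi^2}\,d\alpha.
\end{align*}
Take $b=q_t*\phi_t*(\delta_0-k_t)$. On the support of $\hat b$ we have $1-\lambda_t\ll R^{-2N}$, so $\hat b\ll\ell E_tR^{-N}$. On the same set, \eqref{eq:partial} equals
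$$
(1+O(1/\ell))S(\tau;y,w)=S(\tau;y,w)+O(1).
$$
So \eqref{eq:major} holds uniformly in $\alpha$ and $\xi$. The integration over $\xi$ costs a factor $\ell$.

\emph{The term $\Delta_{3,t}$.} Take $b=q_t-q_t*\phi_t$, so that $\hat b\ll\ell^{3N}E_t$. If $\hat b(\tau)\ne0$, then
$$
r<|\tau-t|\le2\ell^3/W<R/(2W).
$$
By \eqref{eq:sep}, such a $\tau$ is farther than $r$ from every point of $\mc T$, so $\tau\notin\mc S$. Since $0\le\lambda_t\le1$, we may use \eqref{eq:minor} when $|\tau|\le T$. When $|\tau|>T$ we have $E_t\ll W^\kappa/T$, and \eqref{eq:triv} suffices. Hence $\Lambda\ll Z^{\kappa+2}$.

As $|\mc T|\le\ell$, the total error is
$$
\ll\frac{\ell^9}L\big(H(X)R^{-N}+Z^{\kappa+2}\big)\ll\frac{H(X)R^{-N/2}+e^V}L.
$$
Since $\log R\gg_\kappa V^3/\ell^2$, this proves \eqref{eq:main} for both weights $K$. The last assertion of Theorem \ref{thm:log} follows as in part (a) below.
\end{proof}

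\begin{proof}[Proof of Corollary \ref{cor:main}]
For (a), take $V=\delta\ell$ and $N=\lceil\kappa/(c\delta^3)\rceil$, and use $H(X)\ll L^\kappa$. For (b), take $N=1$ and $V=(\log H(X))/(2\kappa)$. Then $V\le\ell$, and $e^V\le H(X)e^{-V}\le H(X)e^{-V^3/\ell^2}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:all} and \ref{thm:typical}}
In this section $K=K_0$ and $m\ge3$. Put
$$
P_1(\tau):=S(\tau;y,z),\qquad P_2(\tau):=S(\tau;z,X),\qquad e_m(P):=\sum_{n\ge m}\frac{P^n}{n!},
$$
and
$$
\mc I:=\hat a\,e^{P_1}e_m(P_2),\qquad\mc I_t:=Q_t\,e^{\lambda_tP_1}e_m(\lambda_tP_2).
$$
The part of $e^\nu$ carried by integers with at least $m$ prime factors above $z$ has transform $e^{P_1}e_m(P_2)$. The proof of Lemma \ref{lem:reduce} is unaffected by restricting to these integers.

In either theorem, the term indexed by $t$ has Fourier transform $\mc I_t$ as a function of $\log x$. This transform satisfies \eqref{eq:decay}, so the term satisfies \eqref{eq:deriv}. By Fourier inversion, the error in either theorem is therefore at most
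\begin{equation}\label{eq:inv}
\int_{\mb R}|\hat\varrho|^2\Big|\mc I-\sum_{t\in\mc T}\mc I_t\Big|\,d\tau,
\end{equation}
up to $1+|\mc T|$ negligible quantities. By Plancherel's theorem and \eqref{eq:BT},
\begin{equation}\label{eq:planch}
\int_{\mb R}|\hat\varrho P_2|^2d\tau\ll\frac1{\log z}.
\end{equation}
It thus suffices to bound $\mc I-\sum\mc I_t$ by a small multiple of $|P_2|^2$.

For $p\ge0$ we have
\begin{equation}\label{eq:em}
e_m(p)\le p^2e^p\min\Big(1,\frac{p^{m-2}}{(m-2)!}\Big),\qquad p\,e_m'(p)\le p^2e^p.
\end{equation}
Since $Q_t\lambda_t\ll E_t$ and $|e_m(\lambda_tP_2)|\le\lambda_t^2e_m(|P_2|)$, we also have
\begin{equation}\label{eq:Icrude}
\mc I\ll E_\tau e^{|P_1|}e_m(|P_2|),\qquad\mc I_t\ll\lambda_tE_te^{|P_1|}e_m(|P_2|).
\end{equation}

Both proofs choose $y$ and $\mc T$ by Lemma \ref{lem:cluster}, with $R\le W$. Given $\tau$, call $t\in\mc T$ \emph{near} if $|\tau-t|<R/(2W)$, and \emph{far} otherwise. By \eqref{eq:sep}, at most one $t$ is near. Every far $t$ has $\lambda_t\ll e^{-\sqrt{R/2}}$. If $|\tau|>T$, then a near $t$ has $|t|\ge T/2$, so \eqref{eq:triv} and \eqref{eq:Icrude} give
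\begin{equation}\label{eq:large}
\mc I\ll L^{-A-1}|P_2|^2,\qquad\mc I_t\ll L^{-A-1}|P_2|^2\qquad(|\tau|>T,\ t\text{ near}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Here $m=3$ and $Q_t=\hat a(t)$. Write $H=H(X)$. Let $\delta>0$ be small. Implied constants may depend on $\e$, but not on $\delta$ or on the parameters $J$ and $R$ below.

We have $P_2\ll1$ and $P_2'\ll L$, and $|\hat\varrho|\ge\frac12$ on $[-2T,2T]$. Let
$$
\mc S:=\{\tau\in[-T,T]:|P_2(\tau)|\ge\delta\}.
$$
Each point of $\mc S$ is the centre of an interval of length $\gg\delta/L$ on which $|P_2|\ge\delta/2$. By \eqref{eq:planch}, a $1/L$-separated subset of $\mc S$ has at most $J$ elements, for some integer $J\ll\delta^{-3}$ independent of $f$ and $X$. Fix $R\ge1/\e$ so large that
$$
R^{-1}+JR^{-2}\log R+Je^{-\sqrt{R/2}}\le\delta.
$$
Apply Lemma \ref{lem:cluster} with $r_0=1/L$. Then $L/R^{3J+1}\le W\le L/R$, so $y\le z$ and $P_1\ll J\log R$.

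By Lemma \ref{lem:basic}, $\hat a\,e^{P_1}\ll H$ for $|\tau|\le T$. For every $\tau$, the same lemma and $0\le\lambda_t\le1$ give
$$
\hat a(t)e^{\lambda_tP_1}\ll E_t^{1-\lambda_t}\big(E_te^{\re P_1}\big)^{\lambda_t}\ll H\,(1+W|\tau-t|)^{(2\kappa+1)\lambda_t}\ll H.
$$
The last step uses the decay of $\hat k$. Hence
\begin{equation}\label{eq:cubes}
\mc I\ll H|P_2|^3\quad(|\tau|\le T),\qquad\mc I_t\ll\lambda_tH|P_2|^3\quad(\tau\in\mb R).
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
\mc I-\sum_{t\in\mc T}\mc I_t\ll\delta H|P_2|^2\qquad(\tau\in\mb R).
\end{equation}
The far terms are acceptable by \eqref{eq:cubes} and the choice of $R$. If $|\tau|>T$, we use \eqref{eq:large} and $H\gg1$. If $\tau\in[-T,T]\setminus\mc S$, we use \eqref{eq:cubes} and $|P_2|<\delta$.

Finally, if $\tau\in\mc S$, there is a near $t$ with $|\tau-t|\le r$. Then $\hat a(\tau)-\hat a(t)\ll E_t/R$ and $1-\lambda_t\ll R^{-2}$. Moreover, $E_te^{\lambda\re P_1}\ll H$ for all $0\le\lambda\le1$. Integrating the derivative of $e^{\lambda P_1}e_3(\lambda P_2)$ over $\lambda_t\le\lambda\le1$, we obtain
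$$
\mc I-\mc I_t\ll\big(R^{-1}+(1+|P_1|)R^{-2}\big)H|P_2|^2\ll\delta H|P_2|^2.
$$
This proves \eqref{eq:claim}.

By \eqref{eq:inv} and \eqref{eq:planch}, the error is $O(\delta H/L)$ once $X$ is large. We now choose $\delta$ small in terms of $\e$ and $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
Choose $\delta=\delta(A,\kappa)>0$ so small that $(14\delta)^{\ell/5}\le L^{-A-\kappa}$. Apply Lemmas \ref{lem:few} and \ref{lem:cluster} with $Z=\sqrt L$, $U=\delta\ell$ and the parameters \eqref{eq:JR}. Then $J$ depends only on $A$ and $\kappa$, the number $R$ is a fixed positive power of $L$, and $L^{1/4}\le W\le L^{1/2}$. Choose $N\ge J$ with $R^N\ge L^{A+\kappa+1}$.

We claim that $\mc I-\sum\mc I_t\ll L^{-A}|P_2|^2$ for every $\tau$. We use throughout that $W^\kappa e^{|P_1|+|P_2|}\ll L^\kappa$.

Each far term is $O(L^\kappa e^{-\sqrt{R/2}}|P_2|^2)$ by \eqref{eq:Icrude}, which is acceptable. The range $|\tau|>T$ is covered by \eqref{eq:large}.

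If $\tau\in[-T,T]\setminus\mc S$, then $|P_2|<\delta\ell$. As $m-2\ge\ell/5$,
$$
\frac{|P_2|^{m-2}}{(m-2)!}\le\Big(\frac{e\delta\ell}{m-2}\Big)^{m-2}\le(14\delta)^{\ell/5}\le L^{-A-\kappa}.
$$
By \eqref{eq:em} and \eqref{eq:Icrude}, $\mc I$ and each $\mc I_t$ are then $O(L^{-A}|P_2|^2)$.

If $\tau\in\mc S$, there is a near $t$ with $|\tau-t|\le r$. Then $\hat a-Q_t\ll E_tR^{-N}$ and $1-\lambda_t\ll R^{-2N}$. Integrating in $\lambda$ as before and using \eqref{eq:em}, we get
$$
\mc I-\mc I_t\ll L^{\kappa+1}R^{-N}|P_2|^2\le L^{-A}|P_2|^2.
$$
This proves the claim, and the theorem follows from \eqref{eq:inv} and \eqref{eq:planch}.
\end{proof}

\section{Proof of Corollary \ref{cor:remez}}
We use Nazarov's form of Tur\'an's lemma \cite{Naz}. There is an absolute constant $C_1$ such that, for $p(v)=\sum_{j\le n}\alpha_je^{it_jv}$ with real $t_j$, any bounded interval $I$, and any $E\subseteq I$ of positive measure,
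\begin{equation}\label{eq:naz}
\sup_I|p|\le\Big(\frac{C_1|I|}{|E|}\Big)^{n-1}\sup_E|p|.
\end{equation}
The constant does not depend on the $t_j$, so they may be allowed to coalesce. Hence \eqref{eq:naz} also holds for $p(v)=\sum_te^{itv}p_t(v)$ with polynomials $p_t$, where $n=\sum_t(1+\deg p_t)$.

Apply Corollary \ref{cor:main}(a), Theorem \ref{thm:log} or Theorem \ref{thm:typical}, as appropriate. In each case $|\mc T|$ is bounded and $W$ is at least a fixed power of $L$. For large $C$ we therefore have $|I|\le\sqrt W$.

Divide the main term indexed by $t$ by $e^{itv}$. By \eqref{eq:deriv}, the result differs on $I$ from a polynomial of degree less than $d$ by $O_d(L^{\kappa+1}W^{-d/2})$. This is negligible for a suitable bounded $d$.

On $I$, the sum under consideration thus equals a function $p$ of the above form, with $n$ bounded, plus an error $O(L^{-1+\delta})$. In the case of Theorem \ref{thm:typical} the error is $O(L^{-A})$. The corollary now follows from \eqref{eq:naz}. \qed

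\begin{thebibliography}{99}
\bibitem{BGS} A. Balog, A. Granville and K. Soundararajan, \emph{Multiplicative functions in arithmetic progressions}, Ann. Math. Qu\'ebec 37 (2013).
\bibitem{BT} R. de la Bret\`eche and G. Tenenbaum, \emph{Remarks on the Selberg--Delange method}, Acta Arith. 200 (2021).
\bibitem{Ell} P. D. T. A. Elliott, \emph{Multiplicative function mean values: asymptotic estimates}, arXiv:1603.03813.
\bibitem{GHS} A. Granville, A. J. Harper and K. Soundararajan, \emph{A new proof of Hal\'asz's theorem, and its consequences}, Compos. Math. 155 (2019).
\bibitem{GHS2} A. Granville, A. J. Harper and K. Soundararajan, \emph{A more intuitive proof of a sharp version of Hal\'asz's theorem}, Proc. Amer. Math. Soc. 146 (2018).
\bibitem{GK} A. Granville and D. Koukoulopoulos, \emph{Beyond the LSD method for the partial sums of multiplicative functions}, Ramanujan J. 49 (2019).
\bibitem{GSSpec} A. Granville and K. Soundararajan, \emph{The spectrum of multiplicative functions}, Ann. of Math. 153 (2001).
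\bibitem{GSDecay} A. Granville and K. Soundararajan, \emph{Decay of mean values of multiplicative functions}, Canad. J. Math. 55 (2003).
\bibitem{Hal68} G. Hal\'asz, \emph{\"Uber die Mittelwerte multiplikativer zahlentheoretischer Funktionen}, Acta Math. Acad. Sci. Hungar. 19 (1968).
\bibitem{Hal71} G. Hal\'asz, \emph{On the distribution of additive and the mean values of multiplicative arithmetic functions}, Studia Sci. Math. Hungar. 6 (1971).
\bibitem{KM} O. Klurman and A. P. Mangerel, \emph{A Hal\'asz-type asymptotic formula for logarithmic means and its consequences}, arXiv:2604.06848.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem{Naz} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994).
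\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).
\bibitem{Sou} K. Soundararajan, \emph{Weak subconvexity for central values of $L$-functions}, Ann. of Math. 172 (2010).
\bibitem{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.
\bibitem{TenMV} G. Tenenbaum, \emph{Moyennes effectives de fonctions multiplicatives complexes}, Ramanujan J. 44 (2017).
\bibitem{Wir} E. Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen II}, Acta Math. Acad. Sci. Hungar. 18 (1967).
\end{thebibliography}
\end{document}
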